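\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cHom}{\mathscr{H}\!om}
\newcommand{\cEnd}{\mathscr{E}\!nd}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Rationality and Unirationality of Hurwitz Spaces\\ of $6$-Gonal Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
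\maketitle

\begin{abstract}
We prove that the Hurwitz space of $6$-gonal curves of genus $g$ is rational over $\QQ$ if $g\geq 1915$ is an odd multiple of $5$. Over an arbitrary field it is unirational for all $g\geq 19$, and stably rational if moreover $g\not\equiv 1,3 \pmod{10}$. The main tool is a description of sextic algebras by trivectors in eight variables. Rationality is obtained by cutting the resulting parameter space with conformal blocks of $E_8$ at level $6$.

\medskip\noindent
2020 Mathematics Subject Classification: 14H10, 14E08, 14M20, 14H60

\noindent
Keywords and Phrases: Rationality, unirationality, Hurwitz space.
\end{abstract}

\section{Introduction}

Let $\HH(d,2g+2d-2)$ be the Hurwitz space of simply branched covers $C\to\PP^1$ of degree $d$ and genus $g$, up to isomorphisms of source and target. For $d\leq 5$ these spaces are classically known to be unirational, see \cite{AC}. For $d=6$, Gei\ss{} \cite{Ge} proved unirationality when
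\[
5\leq g\leq 28\quad\text{or}\quad g=30,31,33,35,36,40,45 .
\]
His argument combines liaison with a computer calculation. It applies in characteristic zero and outside an undetermined finite set of primes. Further individual cases with $d\geq 7$ were settled in \cite{DS,KT,ST}, while the published range for $d=6$ has remained finite, see \cite{FM}. We extend the result of Gei\ss{} as follows.

\begin{theorem}\label{main}
Let $g\geq 5$ and $g\neq 6,8,9,12,18$.
\begin{itemize}
\item[(a)] $\HH(6,2g+10)$ is unirational over every field.
\item[(b)] If $g\not\equiv 1,3\pmod{10}$, it is stably rational over every field.
\item[(c)] If $g\equiv 5\pmod{10}$ and $g\geq 1915$, it is rational over $\QQ$.
\end{itemize}
\end{theorem}

The five excluded genera lie in the range of \cite{Ge}. The congruence in (c) says that the Tschirnhausen bundle of a general cover is a twist of the trivial bundle and has even degree. It then supplies neither a distinguished subbundle nor a point of the target, and every auxiliary choice in the construction has to be cancelled afterwards. We do not prove rationality in every genus, and we have not optimized the bound $1915$.

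The starting point is that a sextic algebra with a chosen element is equivalent, outside codimension two, to a trivector in eight variables modulo the trivectors of a four-dimensional subspace. Exchanging this subspace for a two-dimensional one turns the construction of covers into a sequence of linear problems. Dominance is checked by hand on six small curves and propagated by smoothing combs, as in \cite{KMM}. For (c) we interpret the trivectors through parahoric $E_8$-bundles. Conformal blocks then cut out a copy of the Hurwitz space which is fibred in quintic del Pezzo surfaces.

Several ingredients have precedents. A trivector in eight variables degenerates along a projection of the sextic $\PP^2\times\PP^2$, see \cite{DFMR}. Behind the appearance of $E_8$ is its icosahedral subgroup with finite centralizer \cite{Bo,Lu}. Hecke correspondences and weights of vector bundles were used for rationality questions in \cite{KS,Ho}.

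\begin{corollary}\label{gonal}
For $g$ as in Theorem \ref{main}(c), the locus of $6$-gonal curves in $\mathscr M_g$ is rational over $\QQ$.
\end{corollary}

\section{Preliminaries}

We work over a field $K$ and put $\HH=\HH(6,2g+10)$ and $n=g+5$. In characteristic $2$, simple branching means that a singular fibre has one double point, at which the different has length $2$. The space $\HH$ is geometrically irreducible in every characteristic \cite[Theorem A]{CHT}. A \emph{conic} is a smooth projective curve of genus zero. A vector bundle on a conic is \emph{balanced} if the degrees of its geometric summands differ by at most one, and \emph{perfectly balanced} if they are equal.

Let $\cY$ be the stack of triples $(\cA,h,x)$, where $\cA$ is a locally free commutative algebra of rank $6$, $h$ is a line bundle, and $x$ is a section of $(\cA/\OO)\otimes h$ such that $1,x,\dots,x^4$ are independent in every fibre. A complete curve in $\cY$ has \emph{type} $(n,m)$ if $\deg\cA=-n$ and $\deg h=m$.

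Consider the space $\Aff^7$ of tuples $(I,e_0,e_1,f)$, with $f$ a monic quartic, and put
\[
\Phi=x^2f(x)+e_1Ix+e_0I^2 .
\]
The three-dimensional group $\mathsf G$ of substitutions $x'=\lambda x+\tau I$, $I'=\mu I$ acts on $\Aff^7$ by rewriting $\lambda^6\Phi$ in the same form in terms of $x'$ and $I'$.

\begin{proposition}\label{algebras}
We have $\cY\cong[\Aff^7/\mathsf G]$. The general algebra in $\cY$ is \'etale, and outside codimension two the algebras are \'etale except for at most one double point.
\end{proposition}

\begin{proof}
A \emph{frame} consists of a trivialization of $h$, a lift $x\in\cA$, and an element $y$ such that $1,x,\dots,x^4,y$ is a basis and $xy\in\OO$. Locally, start with any lift and any $y$ completing the basis. Subtracting a scalar from $x$, and then a cubic polynomial in $x$ from $y$, produces a frame. Both corrections are unique. Hence frames correspond to trivializations of $h$ together with classes of such $y$ modulo $1,\dots,x^3$.

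In a frame write $xf(x)=Iy-c_0$, $xy=c_1$ and $y^2=e_1y-p(x)$, with $f$ a monic quartic and $p=e_0x^4+\cdots$. The identities $x\cdot y^2=(xy)y$ and $y\cdot xf(x)=(xy)f(x)$ give
\[
xy=-e_0I,\qquad xf(x)=I(y-e_1),\qquad y^2=e_1y-e_0f(x).
\]
Conversely, these relations define an algebra over $\Aff^7$ which is spanned by $1,\dots,x^4,y$ and equals $\OO[x]/(\Phi)$ where $I\neq0$. It is therefore free of rank $6$, and $\Aff^7$ classifies framed objects.

Rescaling $h$ by $\lambda$ and replacing the class of $y$ by that of $\mu'y+\tau'x^4$ gives the substitution with $\tau=-\lambda\tau'/\mu'$ and $\mu=\lambda^5/\mu'$. Thus changes of frame are parametrized by $\mathsf G$. They act and compose as stated, since they do so on the dense set $I\neq0$.

The last assertion is clear for $I\neq0$, and the relations show that the general algebra with $I=0$ is \'etale.
\end{proof}

Let $W$ be a vector bundle of rank $8$ and $L$ a line bundle. We identify $(W,L)$ with its twists $(W\otimes N,L\otimes N^{-3})$, so that the structure group is $G_0=\mathrm{GL}_8/\mu_3$. Equivalently, we may \emph{normalize} by fixing an isomorphism $\det W\otimes L^3\cong\OO$. Let $\cX_A$ be the stack of such pairs together with a subbundle $A\subset W$ of rank $4$ and a section $\omega$ of $(\wedge^3W/\wedge^3A)\otimes L$. Put $Q=W/A$.

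\begin{proposition}\label{trivectors}
The stack $\cY$ is isomorphic to an open substack of $\cX_A$ whose complement has codimension at least two. On $\cY$ the bundles $Q^*$ and $\cA/\langle1,x\rangle$ agree up to a twist. Along a curve of type $(n,m)$ we have the slopes
\begin{equation}\label{slopes}
\mu(\wedge^3W\otimes L)=\frac{n-6m}{8},\qquad \mu(\wedge^3Q\otimes L)=\frac{9m-n}{4}.
\end{equation}
\end{proposition}

\begin{proof}
We work locally and omit wedge signs. The indices $i,j\in\{0,1,2\}$ are read modulo $3$. Outside codimension $4$, the image of $\omega$ in $\wedge^3Q$ is $z_0z_1z_2$ for some basis $z_0,\dots,z_3$ of $Q$. There are unique lifts of $z_0,z_1,z_2$ to $W$ for which $\omega$ has no terms $z_iz_ja$ with $a\in A$. The remaining terms of degree one in $A$ have the form $z_3\sum z_ia_i$. Outside codimension $2$, the $a_i$ span a subbundle $A_3$ of rank $3$. Completing them to a basis of $A$ by $a_3$, we get
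\[
\omega=z_0z_1z_2+z_3\sum z_ia_i+\sum p_ia_{i+1}a_{i+2}+\sum r_ia_ia_3,\qquad p_i,r_i\in Q .
\]
Put $Q_3=\langle z_0,z_1,z_2\rangle$ and $h=(A/A_3)\otimes(Q/Q_3)^{-1}$, and define
\[
r\colon Q_3\to Q\otimes h,\quad z_i\mapsto r_i,\qquad\qquad q=z_3^2-\sum z_ip_i\in\mathrm{Sym}^2Q .
\]
All changes of our choices are composed of the following ones.
\begin{itemize}
\item[(i)] Changing the basis of $Q_3$, or rescaling $z_3$ or $a_3$, preserves $r$ and multiplies $q$ by a unit.
\item[(ii)] If $z_3=z_3'+cz_0$, the new lifts of $z_1,z_2$ are $z_1-ca_2$ and $z_2+ca_1$. Only $p_0$ changes, to $p_0-2cz_3'-c^2z_0$. So $r$ and $q$ are preserved.
\item[(iii)] Adding a multiple of $a_3$ to the lift of $z_3$ adds a multiple of the inclusion to $r$. Adding an element of $A_3$ to it changes $(p_i)$ by an arbitrary Koszul relation of the $z_i$.
\item[(iv)] Adding an element of $A_3$ to $a_3$ adds to $q$ an arbitrary combination of the minors $z_ir_j-z_jr_i$.
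\end{itemize}
Outside codimension $3$, the map $Q_3\to(Q/Q_3)\otimes h$ induced by $r$ is onto, with kernel $Q_2$. Outside codimension $2$, so is $Q_2\to(Q_3/Q_2)\otimes h$, with kernel $Q_1$. These four conditions define our open substack.

Choose a trivialization of $h$ and a basis $z_0,z_1$ of $Q_2$ with $z_0\in Q_1$. By (iii) there is a unique way to achieve $r(z_0)=Iz_1$ for some function $I$. Put $z_2=r(z_1)$ and $z_3=r(z_2)$. The minors are now
\[
z_0z_2-Iz_1^2,\qquad z_0z_3-Iz_1z_2,\qquad z_1z_3-z_2^2 .
\]
By (iv) there is a unique way to achieve
\[
q=z_3^2+f_1z_2z_3+f_2z_2^2+f_3z_1z_2+f_4z_1^2+e_1z_0z_1+e_0z_0^2,
\]
and then (iii) brings $(p_i)$ uniquely into a fixed normal form. So the normal forms make up $\Aff^7$, with $f=x^4+f_1x^3+\dots+f_4$.

For $I\neq0$ the minors define the twisted cubic $(I:x:x^2:x^3)$. On it, $r$ is multiplication by $x$ and $q$ restricts to $\Phi$. Up to twisting, the remaining choices rescale $h$ by $\lambda$ and replace $(z_0,z_1)$ by $(\mu z_0,\lambda z_1+\tau z_0)$. This is the action of $\mathsf G$, so Proposition \ref{algebras} gives the isomorphism.

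Pair $z\in Q=\langle I,x,x^2,x^3\rangle$ with $\varphi\in\cA$ by taking the coefficient of $x^5$ in $z\varphi$ modulo $\Phi$. This pairing kills $1$ and $x$. On $y,x^4,x^3,x^2$ it is regular and unitriangular, and changes of frame multiply it by units. This identifies $Q^*$.

Finally, twist so that $Q/Q_3=\OO$. Since $I=1\wedge x\wedge\dots\wedge x^5$ has degree $15m-n$, the graded pieces of $Q$ have degrees $0,m,2m,n-12m$. Moreover $L=\det Q^{-1}$, $A_3=Q_3^*\otimes L^{-1}$ and $A/A_3=h$. Hence $\deg Q=n-9m$ and $\deg A=2n-17m$, which gives (\ref{slopes}).
\end{proof}

\section{Trivector construction}

For a flag $D\subset A\subset W$ of ranks $2,4,8$, consider the subbundles
\[
N_A=\wedge^3A,\qquad N_{DA}=(\wedge^2D)\wedge A,\qquad N_D=(\wedge^2D)\wedge W
\]
of $\wedge^3W$, of ranks $4,2,6$. Define $\cX_{DA}$ and $\cX_D$ like $\cX_A$, using the flags $D\subset A\subset W$ and $D\subset W$ and taking $\omega$ modulo $N_{DA}$ and $N_D$. There are forgetful maps
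\[
\cX_A\longleftarrow\cX_{DA}\longrightarrow\cX_D .
\]
In each case the pairs $(\eta,c)\in(\wedge^3W\otimes L)\oplus\OO$ with $\eta\equiv c\,\omega$ form an extension of $\OO$ by $N_\bullet\otimes L$. We call these extensions $V,S,R$. They have ranks $5,3,7$, and on $\cX_{DA}$ we have
\begin{equation}\label{quotients}
V/S=D\otimes\det(A/D)\otimes L,\qquad R/S=\det D\otimes Q\otimes L .
\end{equation}

Put $T=W/D$ and let $\beta$ be the image of $\omega$ in $\wedge^3T\otimes L$. We call $\beta$ \emph{nondegenerate} if the contraction $T^*\to\wedge^2T\otimes L$ is injective in every fibre. This fails only in codimension $5$. For nondegenerate $\beta$ the cokernel is a vector bundle $F$ of rank $9$.

\begin{proposition}\label{tower}
\begin{itemize}
\item[(a)] $\cX_{DA}$ is the open part of $\Gr(3,V)\to\cX_A$, and also of $\Gr(3,R)\to\cX_D$, where the subbundle $S$ surjects onto $\OO$.
\item[(b)] Over the stack of quadruples $(D,T,L,\beta)$ with $\beta$ nondegenerate, $\cX_D$ is the total space of $D\otimes F$.
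\end{itemize}
\end{proposition}

\begin{proof}
The planes in $N_A$ are the $N_{DA}$ for varying $D$, and the planes in $N_D$ are the $N_{DA}$ for varying $A$. A subbundle $S$ as in (a) amounts to such a plane together with a lift of $\omega$ modulo this plane.

For (b), split $W=D\oplus T$ locally. Then $\omega=\beta+u$ with $u\in D\otimes\wedge^2T\otimes L$. Changing the splitting by $\phi\in D\otimes T^*$ adds to $u$ the contraction of $\beta$ with $\phi$.
\end{proof}

This leads to the following construction of sextic covers of a conic $B$.
\begin{enumerate}
\item Fix balanced bundles $D,T,L$ of ranks $2,6,1$ on $B$ and choose a general $\beta\in H^0(\wedge^3T\otimes L)$.
\item Choose a general $u\in H^0(D\otimes F)$. This determines $W$, $\omega$ and $R$.
\item Choose a general homomorphism from a balanced bundle $S$ of rank $3$ to $R$. This determines $A$, and Proposition \ref{trivectors} yields $C=\mathrm{Spec}\,\cA$.
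\end{enumerate}
The next definition collects what is needed for this to work.

\begin{definition}
A map from a conic to $\cX_{DA}$ is a \emph{good curve} if
\begin{itemize}
\item[(G1)] $\beta$ is nondegenerate, and $H^1$ vanishes for each of the bundles
\begin{gather*}
\wedge^3T\otimes L,\qquad D\otimes F,\qquad \cHom(S,R/S),\\
\cHom(S,V/S),\qquad \cEnd\,S,\qquad \cEnd\,Q;
\end{gather*}
\item[(G2)] its image in $\cX_A$ lies in $\cY$, and $\cA$ is generically \'etale with at worst one double point in each fibre.
\end{itemize}
\end{definition}

Both conditions are open. A curve is \emph{free} if the pullback of the tangent complex, twisted by $\OO(-1)$, has no $\mathbb H^1$. The evaluation map is then smooth. So a general deformation of a free curve avoids any given locus of codimension two and meets any given dense open set. In particular, by Propositions \ref{algebras} and \ref{trivectors}, \emph{a free curve satisfying (G1) deforms to a good one.}

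For the rest of this section, $K$ is algebraically closed.

\begin{proposition}\label{handles}
There are free good curves of types $(6,1)$, $(12,2)$, $(18,3)$ and $(9,1)$ with $\deg D$ even.
\end{proposition}

\begin{table}[ht]
\[
\footnotesize
\begin{array}{c|c|c|c|c|c|c}
(n,m)&D&A/D&Q&S&V/S&R/S\\ \hline
(6,1)&0,0&0,-1&1,0,0,0&0,0,-1&-1,-1&1,0,0,0\\
(12,2)&-1,-1&0,0&1,1,0,0&-1,-1,-2&-1,-1&-1,-1,-2,-2\\
(18,3)&-1,-1&0,-1&1,1,1,0&-1,-2,-2&-2,-2&-1,-1,-1,-2\\
(9,1)&0,0&1,0&0,0,0,0&1,0,0&1,1&0,0,0,0
\end{array}
\]
\caption{Splitting types along the four initial curves}\label{table}
\end{table}

\begin{proof}
Take $L=\OO$. Take $W=\OO^8$ in the first three cases and $W=\OO(1)\oplus\OO^7$ in the last. Choose $D\subset A$ as in Table \ref{table}, built from summands of $W$ and copies of $\OO(-1)\subset\OO^2$, and let $\omega$ be general.

Since $\wedge^3W$ is globally generated, the curve is free and $\beta$ is nondegenerate. The bundles $T$ and $F$ are globally generated, which gives the first two vanishings in (G1). Since $H^1(\wedge^3W)=0$, the bundle $S$ is a general extension of $\OO$ by $\det D\otimes(A/D)$, so it splits as in the table. The other vanishings follow from (\ref{quotients}), and the types from (\ref{slopes}).
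\end{proof}

\begin{proposition}\label{teeth}
For $m=2,3$ there is a free good curve of type $(5m,m)$ along which $\wedge^3T\otimes L$ is globally generated, the other five bundles in (G1) are trivial, and $D$ is perfectly balanced.
\end{proposition}

\begin{proof}
We first find a curve in $\cX_D$ with $D\otimes F$ trivial and $H^1(\wedge^3W\otimes L)=0$. Below, $v_i$ and $w_j$ denote the generators of the summands $\OO$ and $\OO(1)$ of $T$.

\emph{The case $m=2$.} Take $T=\OO^2\oplus\OO(1)^4$, $L=\OO(-1)$, $D=\OO(-1)^2$ and
\[
\beta=v_1v_2w_0+v_1(s\,w_2w_3+t\,w_3w_1)+v_2(s\,w_3w_1+t\,w_1w_2),
\]
where $s,t$ are coordinates on $\PP^1$. The contraction $H^0(\wedge^2T^*(1))\to H^0(T)$ is a map of $10$-dimensional spaces. It is the direct sum of an isomorphism onto $\langle v_1,v_2,sw_0,tw_0\rangle$ and, up to sign, the map
\[
K^3\oplus K^3\to K^3\oplus K^3,\qquad(\xi,\zeta)\mapsto(\xi\times \epsilon_1+\zeta\times \epsilon_2,\ \xi\times \epsilon_2+\zeta\times \epsilon_3),
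\]
where $(\epsilon_i)$ is the standard basis. The latter is bijective in every characteristic. As $T$ is globally generated, $\beta$ is nondegenerate, and $H^0(F^*)=0$. Since $\deg F=9$, we get $F=\OO(1)^9$.

The extension class of $W$ is the image of $u$ in $H^1(D\otimes T^*)$. The connecting map $H^0(F(-1))\to H^1(T^*(-1))=K^4$ has rank at least $3$, because $h^1(\wedge^2T(-2))=1$. So for general $u$ the map $H^0(T(-1))\to H^1(D(-1))$ is onto. Then $W$ is globally generated, and $H^1(\wedge^3W\otimes L)=0$.

\emph{The case $m=3$.} Take $T=\OO^3\oplus\OO(1)^3$, $L=\OO$, $D=\OO(-2)^2$ and
\[
\beta=v_1v_2v_3+X_1w_2w_3+X_2w_3w_1+X_3w_1w_2 .
\]
Here the $X_k\in\langle v_1,v_2,v_3\rangle\otimes H^0(\OO(2))$ are $3\times3$ matrices, chosen with $X_1=1$ and $[X_2,X_3]$ invertible. For instance, let $X_2$ be diagonal with distinct entries and $X_3$ a cyclic permutation. The contraction $H^0(\wedge^2T^*(1))\to H^0(T(1))$ is the direct sum of an isomorphism of $6$-dimensional spaces and the map
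\[
K^9\to K^9,\qquad(\xi_k)_k\mapsto(X_k\xi_{k+1}-X_{k+1}\xi_k)_k .
\]
A vector in the kernel has $\xi_k=X_k\xi_1$ and $[X_2,X_3]\xi_1=0$, so it is zero. As before, $\beta$ is nondegenerate and $F=\OO(2)^9$.

The image of $H^0(F(-2))$ in $H^1(T^*(-2))$ is the kernel of the map to $H^1(\wedge^2T(-2))$, which is $H^1(\OO(-3))^3$. So for general $u$, the bundle $W$ is the sum of $\OO^3$ and a general extension of $\OO(1)^3$ by $\OO(-2)^2$. Thus $W=\OO^7\oplus\OO(-1)$, and $H^1(\wedge^3W)=0$.

\emph{Conclusion.} In both cases keep $D\subset W$ and replace $\omega$ by a general section. This preserves the splitting type of $F$. It makes $R$ a general extension of $\OO$ by $N_D\otimes L=\OO(-m-1)^m\oplus\OO(-m)^{6-m}$, so $R=\OO(-m)^7$. Choose a general $S=\OO(-m)^3\subset R$. Then (\ref{quotients}) gives $V/S=\OO(-m)^2$ and $Q=\OO(1)^4$. The curve is free by Proposition \ref{tower}, and its type follows from (\ref{slopes}).
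\end{proof}

\section{Proof of the dominance}

\begin{theorem}\label{existence}
For $g$ as in Theorem \ref{main} there is a good curve over $\overline K$ of type $(n,m)$ with $m=\lfloor n/5\rfloor$ and $\deg D$ even.
\end{theorem}

\begin{proof}
We can write $n=n_0+10i+15j$ with $i,j\geq0$ and $n_0\in\{6,9,10,12,15,18\}$. Take a general curve with first invariant $n_0$ from Proposition \ref{handles} or \ref{teeth}. The curves of Proposition \ref{teeth} sweep out dense open subsets of $\cX_{DA}$. We may therefore attach $i$ curves of type $(10,2)$ and $j$ curves of type $(15,3)$ at distinct points.

The six bundles in (G1) are globally generated on the teeth of this comb, so they have no $H^1$ on the comb. By the first three vanishings, $\beta$, $u$ and $S$ extend successively to a smoothing. The nearby smooth curves are good, and degrees add.
\end{proof}

\begin{theorem}\label{dominance}
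A general good curve of this type defines a point of $\HH$, and the resulting rational map to $\HH$ is smooth and dominant.
\end{theorem}

\begin{proof}
Forgetting $S\subset V$ is a smooth map of stacks of curves, since $H^1(\cHom(S,V/S))=0$. By Proposition \ref{trivectors}, $(\cA/\OO)\otimes h$ is an extension by $\OO$ of a balanced bundle of rank $4$ and degree $5m-n\in[-4,0]$. So it has no $H^1$, and forgetting $x$ is smooth too. We also get $H^0(\cA/\OO)=0$, so the cover is connected.

A finite, generically \'etale local complete intersection morphism deforms freely and independently near its branch points. Our cover is locally of degree two at its ramification points. Hence its general deformation is smooth and simply branched, of genus $n-5$. Dominance follows from the irreducibility of $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
By (G1), every deformation of $(D,T,L)$ lifts to the curve. So $D$ and $T$ are balanced on a general good curve, and the good curves with given degrees form an irreducible family. Fix balanced bundles $D_0,T_0,L_0,S_0$ of the normalized degrees on $B_0=\PP^1_K$. Let $Z$ parametrize a normalizing isomorphism together with those choices in steps 1--3 which give a good curve. It is a nonempty open subset of a tower of vector bundles, hence rational over $K$. It dominates $\HH$, and (a) follows.

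In (b), either $n$ is odd, or $n$ and $m$ are both even. In the second case all four degrees are even, by (\ref{slopes}) and Theorem \ref{existence}. A balanced bundle of even degree exists on every conic. In this case we define $Z$ using the generic plane conic over $K(\PP^5)$ as $B_0$. It is still rational over $K$.

The generic cover has trivial automorphism scheme. Indeed, its branch points move independently, it has no deck transformations, and $C$ has no vector fields. So it is defined over $K(\HH)$, with target a conic $B$. A point of $Z$ above it consists of the following successive choices.
\begin{itemize}
\item An isomorphism $B\cong\PP^1$ if $n$ is odd, which exists since $\det\cA$ has odd degree. If $n$ is even, an anticanonical embedding $B\subset\PP^2$.
\item A general point $x$ of $\PP H^0((\cA/\OO)(m))$.
\item A general element of $\Hom(S_0,V)$.
\item Isomorphisms $D_0\cong D$, $T_0\cong T$ and $L_0\cong L$.
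\end{itemize}
Each choice ranges over a dense open subset of an affine or projective space. Hence $K(Z)$ is purely transcendental over $K(\HH)$.
\end{proof}

\section{Proof of the rationality}

Now let $K=\QQ$ and $n=5m$, with $m\geq384$ even. Geometric statements are checked over $\mathbb C$.

Smooth a comb all of whose components have type $(10,2)$. This gives free good curves along which the last five bundles in (G1) are trivial. Along them $D$, $V$, $R$ and $\cA/\OO$ are perfectly balanced. Let $M_{DA}$ be the irreducible stack of these curves, with variable conic $B$. Let $M_A$ and $M_D$ be its images in the stacks of curves in $\cX_A$ and $\cX_D$. Then $M_A$ is birationally a $\PP^4$-bundle over $\HH$, the fibres being the choices of $x$.

We shall fibre $M_A$ over $M_D$ in Grassmannians $\Gr(3,5)$, and find a linear system which cuts hyperplanes on the fibres of both fibrations.

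\subsection*{The group $E_8$}

Let $G$ be split of type $E_8$, with Bourbaki's numbering and fundamental weights $\varpi_j$. Grade its Lie algebra by the coefficient of $\alpha_2$. The degree zero subgroup is $G_0$, we have $\fg_1=\wedge^3K^8$, and $\fg_2,\fg_3$ have dimensions $28$ and $8$. Put
\[
\Gamma=G_0\ltimes\exp(\fg_2\oplus\fg_3),\qquad\dim\Gamma=100 .
\]
Let $P_5,P_{35},P_3$ be the parabolic subgroups containing the negative Borel subgroup whose Levi factors omit the indicated nodes. They meet $G_0$ in the stabilizers of $A$, of $D\subset A$, and of $D$. Their Lie algebras meet $\fg_{>0}$ in $N_A,N_{DA},N_D\subset\fg_1$. Taking the open orbit of $G_0\exp\fg_{>0}$ on each flag variety gives open immersions
\[
\cX_A\subset[\Gamma\backslash G/P_5],\qquad \cX_{DA}\subset[\Gamma\backslash G/P_{35}],\qquad \cX_D\subset[\Gamma\backslash G/P_3],
\]
compatible with the projections.

Along a curve in $M_{DA}$ the two relative tangent bundles $\cHom(S,V/S)$ and $\cHom(S,R/S)$ are trivial. Their weights span the root lattice. So the Levi bundle of the $P_{35}$-bundle is geometrically trivial, and hence so is the $P_{35}$-bundle itself.

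Let $M_0$ be the stack of conics with a $\Gamma$-bundle such that $\fg_1$ has slope $-m/8$ and the induced $G$-bundle is geometrically trivial. It is irreducible of dimension $10m-103$. We have shown that $M_A,M_{DA},M_D$ are open in the bundles over $M_0$ with fibres $G/P_5$, $G/P_{35}$, $G/P_3$.

We use twice the following criterion. A linear action is generically free if the fixed space of every element $\gamma\neq1$ has codimension greater than the dimension of the group.

\begin{proposition}\label{grassmann}
The generic stabilizer of $M_0$ is trivial. Let $\Delta$ be a closed subset of codimension at least $7$ in the generic fibre $G/P_5$. Then $M_A$ is birational to a $\Gr(3,5)$-bundle over $M_D$ whose general fibre lies in a fibre $G/P_5$, avoids $\Delta$, and inherits the Pl\"ucker polarization from $\varpi_5$.
\end{proposition}

\begin{proof}
Generically, $M_0$ is the quotient of $H^1(\fg_2\oplus\fg_3)$ by the automorphism group of $\PP^1$ with a balanced $G_0$-bundle. This group has dimension $67$. The dual space consists of the sections of a bundle of rank $36$ whose summands have degree at least $90$.

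If $\gamma$ acts nontrivially on $\PP^1$, evaluation at two general points and their images shows that its fixed space has codimension at least $72$. Otherwise evaluation at $90$ general points gives codimension at least $90$, because $G_0$ acts faithfully on $\fg_2\oplus\fg_3$. This proves the first claim. In particular, the generic fibres above are twists by a $G$-torsor over $\QQ(M_0)$.

Let $\mathsf V$ be the corresponding twist of the representation $V_{\varpi_2}$. The lowest weight line generates submodules of dimensions $5,3,7$ under $P_5,P_{35},P_3$. These give tautological subspaces $\mathsf V_5\supset\mathsf V_{35}\subset\mathsf V_3$ of $\mathsf V$. The fibres of $G/P_{35}$ over $G/P_5$ and over $G/P_3$ are $\Gr(3,\mathsf V_5)$ and $\Gr(3,\mathsf V_3)$.

Choose a general subspace $\Pi\subset\mathsf V$ of codimension two over $\QQ(M_0)$. Consider the locus in $G/P_{35}$ where $\Pi$ contains $\mathsf V_{35}$ and is transverse to $\mathsf V_5$ and $\mathsf V_3$. It is nonempty, because the variety of pairs with $\mathsf V_{35}\subset\Pi$ is irreducible and dominates the space of all $\Pi$. The locus is open in $G/P_5$, via $\mathsf V_{35}=\mathsf V_5\cap\Pi$. It is also open in the bundle $\Gr(3,\mathsf V_3\cap\Pi)$ over $G/P_3$. This gives the fibration.

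A general translate of one of these six-dimensional Grassmannians avoids $\Delta$, by Kleiman's theorem. Hence so does the general fibre for general $\Pi$.
\end{proof}

\begin{proposition}\label{base}
$M_D\times\PP^2$ is rational over $\QQ$.
\end{proposition}

\begin{proof}
Twist so that $D$ is trivial. Then $F$ is trivial, $\deg T=5m$ and $\deg L=-2m$. For general $u$, the pair $(D,u)$ is a plane in $H^0(F)$. We regard $\PP^2$ as the space of divisors $\Xi$ of degree two on $B$.

Let $\mathcal J$ be the stack of tuples $(B,\Xi,T,L)$, with $\Xi$ reduced and $T$ balanced, together with a section of $\wedge^3T\otimes L$ over $30\Xi$. Here we do not identify twists. So every object has a group $\mathbb G_m$ of automorphisms, acting with weight $1$ on $T$ and weight $-3$ on $L$.

The automorphism group of $(B,\Xi,T,L)$ modulo $\mathbb G_m$ has dimension $37$. Let $\gamma\neq1$ be one of its elements. If $\gamma$ is trivial on $B$, then $\gamma-1$ has a nonzero matrix entry of degree at most $3$ on $\wedge^3T\otimes L$. So it has rank at least $57$ over $30\Xi$. Otherwise $\gamma$ exchanges the points of $\Xi$, or acts on their tangent lines by scalars different from $1$. In both cases it fixes at most half of the $1200$ dimensions; in the second, compare consecutive orders of vanishing. Thus $\mathcal J$ is generically a $\mathbb G_m$-gerbe over a variety $J$.

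On such a gerbe over a field, vector bundles of weight $-1$ are modules over a central simple algebra, see \cite{Ho}. They are determined by their rank, which can be any multiple of the index. Our gerbe carries a line bundle of weight $-3$ and the bundle $H^0(T^*|_\Xi)$ of weight $-1$ and rank $12$. So its index is a power of $3$ dividing $12$. Hence there is a bundle $F_0$ of weight $-1$ and rank $9$ at the generic point.

The global sections $\beta$ form an affine bundle over $J$ of rank $r=20(m/2-59)$, and $H^0(F)\cong F_0$ at its generic point. Therefore $M_D\times\PP^2$ is birational to $Y\times\Aff^r$, where $Y=\Gr(2,F_0)$.

Over $Y$ the gerbe has line bundles of weights $-2$ and $-3$, so it is trivial. Add a plane embedding of $B$ and isomorphisms of $T,L$ with fixed bundles on the generic plane conic, modulo $\mathbb G_m$. This gives a purely transcendental extension of $\QQ(Y)$ of degree $8+36+1-1=44$. It is also the function field of a trivial $\Gr(2,9)$-bundle over the rational variety of plane conics with a line and a section over $30\Xi$. So $Y\times\Aff^{44}$ is rational, and $r\geq44$.
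\end{proof}

\subsection*{Parahoric bundles}

The nodes $0,1,\dots,8$ of the affine diagram have the marks
\[
(c_j)=(1,2,3,4,6,5,4,3,2).
\]
Label each point $t$ of an auxiliary line $\PP^1$ by a nonempty set $J_t$ of nodes, with $J_t=\{0\}$ for almost all $t$. Let $\Bun(J_\bullet)$ be the stack of parahoric $G$-bundles whose Levi quotient $L_{J_t}$ at $t$ omits the nodes in $J_t$. The label $\{0\}$ means no extra structure, and $\{0,j\}$ means a point of $G/P_j$. We recall the following facts.
\begin{itemize}
\item[(P1)] $\Bun(J_\bullet)$ is smooth and connected, of dimension $-248+\frac12\sum_t(248-\dim L_{J_t})$. Deleting nodes from a label is a fibration in flag varieties of the new Levi quotient \cite{He}.
\item[(P2)] A label $\{j\}$ is equivalent to an orbifold point of order $c_j$ with monodromy $\exp(2\pi i\varpi_j/c_j)$ \cite{BS}.
\item[(P3)] Line bundles correspond to collections of weights $\sum_{j\in J_t}l_j\Lambda_j$ whose \emph{level} $\sum c_jl_j$ is independent of $t$. Here $l_j$ is the degree on the lines of type $j$ in the affine flag variety at $t$. Global functions are constant. For dominant weights, the sections are the conformal blocks of that level with weights $\sum_{j\neq0}l_j\varpi_j$.
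\end{itemize}
For Iwahori labels, (P3) is proved in \cite{LS,So}. The general case follows by descent along the flag fibrations.

Fix three rational points $t',t'',\infty$. We list the labels at these points in this order, as in $\Bun(1|2|05)$.

\begin{proposition}\label{hecke}
The classifying stack of $\Gamma$ is open in $\Bun(1|2|0)$, so $\cY$ is open in $\Bun(1|2|05)$. The discriminant divisor of $\cA$ is a pullback under the $\PP^4$-bundle $\Bun(1|2|05)\to\Bun(1|2|5)$. On a general fibre $\cA$ is constant, and $x$ gives a linear isomorphism of this fibre with $\PP(\cA/\OO)$.
\end{proposition}

\begin{proof}
On the weighted projective line $\PP(2,3)$, take the $G$-bundle induced from $\OO(1)$ by the cocharacter $\varpi_2$. Its monodromies have centralizers of types $D_8$ and $A_8$, so the labels are $\{1\}$ and $\{2\}$. Its adjoint bundle $\bigoplus_{|j|\leq3}\fg_j\otimes\OO(j)$ has $H^1=0$ and $H^0=\fg_0\oplus\fg_2\oplus\fg_3$. So it is rigid, with automorphism group $\Gamma$.

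The restriction $\mathrm{Pic}\,\Bun(1|2|05)\to\mathrm{Pic}\,\cY$ is a surjection of free groups of rank two, by (P3) and Proposition \ref{algebras}. Hence it is injective. As global functions are constant, the complement of $\cY$ contains no divisor. So a general line $\ell$ in a general fibre $\PP^4$ lies in $\cY$. Let $(n',m')$ be its type.

The generator $6\Lambda_0$ of $\mathrm{Pic}\,\Bun(1|2|0)$ restricts to a generator of the character group of $\Gamma$, that is, to the normalized $L^{\pm1}$. By (\ref{slopes}) we get $6m'-n'=\pm6$. The line bundle attached to the character $\varpi_5$ of $P_5$ is $\Lambda_5-5\Lambda_0$. It has degree $0$ on our curve of type $(10,2)$. It has degree $1$ on our curve of type $(6,1)$, which for constant $\omega$ is a line in $G/P_5$. These two values determine it on $\cY$, and we get $n'-5m'=-5$. Thus $(n',m')$ is $(0,1)$ or $(-60,-11)$. The discriminant has degree $2n'$ and is not zero on $\ell$, so $(n',m')=(0,1)$.

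Therefore the discriminant is a pullback. A general fibre meets $\cY$ in a simply connected open set on which $\cA$ is \'etale, hence constant, and $x$ is given there by linear forms.

These forms define an isomorphism if the map from the fibre to $\cY$ is quasi-finite. So it suffices to find one point of $\Bun(1|2|5)$ with finite automorphism group. Embed the icosahedral group $\mathfrak A_5\subset\mathrm{PGL}_2$ in $G$ by the principal homomorphism. Its elements of orders $2,3,5$ have centralizers of types $D_8$, $A_8$, $A_4A_4$, of dimensions $120,80,48$, see \cite{Lu}. The associated bundle on $[\PP^1/\mathfrak A_5]$ is such a point, since the character formula gives $2\dim\fg^{\mathfrak A_5}=120+80+48-248=0$.
\end{proof}

A map $B\to\Bun(J_\bullet)$ gives an $L_{J_t}$-bundle $\cE_t$ on $B$ for every $t$. We now make all the $\cE_t$ trivial, by modifications in the manner of Langton \cite{La}.

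\begin{proposition}\label{langton}
Put $k=\lfloor m/6\rfloor$. For a suitable $j\in\{2,4,7\}$, let $\cN_0$ be the stack of unordered $k$-tuples $t_1,\dots,t_k$ together with a bundle having the labels $1|j|0$ at $t',t'',\infty$ and $\{8\}$ at each $t_i$. Then canonical modifications at $t''$ and at the $t_i$ define a dominant rational map $\rho\colon M_0\dashrightarrow\cN_0$ over $\QQ$.
\end{proposition}

\begin{proof}
Suppose that a map $B\to\Bun(J_\bullet)$ has $\cE_t$ trivial for almost all $t$. Then its deformations are unobstructed and surject onto those of any finite collection of the $\cE_t$. Indeed, the obstructions lie in $H^2$ of vector bundles on $B\times\PP^1$ which are trivial on the general $B\times\{t\}$, and these groups vanish by Leray.

This applies to the maps $B\to\Bun(1|2|0)$ given by points of $M_0$, because $\cE_\infty$ is trivial. So for a general point of $M_0$ the bundles $\cE_{t'}$ and $\cE_{t''}$ are rigid, and $h^1(\mathrm{ad}\,\cE_t)\leq1$ for all other $t$. This leaves the following possibilities.
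\begin{itemize}
\item The class of $\cE_{t'}$ in $\pi_1(L_{\{1\}})=\ZZ/2$ is the image of $\pm m\in\pi_1(\Gamma)=\ZZ$. As $m$ is even, $\cE_{t'}$ is trivial.
\item We have $L_{\{2\}}=\mathrm{SL}_9/\mu_3$. So $\cE_{t''}$ is trivial, or given by the third or sixth fundamental coweight. These belong to the nodes $7$ and $4$.
\item At the remaining points $t_1,\dots,t_k$ where $\cE_t$ is nontrivial, it is given by the highest coroot, which belongs to the node $8$. The number $k$ is computed below.
\end{itemize}

Wherever $\cE_t$ is nontrivial, its Harder--Narasimhan reduction enlarges the label $\{i\}$ to $\{i,j\}$, with $(i,j)=(0,8)$, $(2,4)$ or $(2,7)$. The new Levi bundle is given by a central cocharacter $\nu$ of norm $2$, and is rigid. Conversely, every reduction of this type is the Harder--Narasimhan reduction. Hence $M_0$ is birational to an open part of the stack of maps with the enlarged labels and variable $t_1,\dots,t_k$.

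Now delete the node $i$. The simple factor of $L_{\{j\}}$ containing $i$ has type $A_1$, $A_1$ or $E_6$. Its highest coroot is central in $L_{\{i,j\}}$, so it equals $\pm\nu$. The relation $\sum c_l\alpha_l=0$ shows that $\alpha_i$ and $\alpha_j$ have opposite signs on $\nu$. The relative tangent bundle for deleting $j$ is negative, by the Harder--Narasimhan property. So the one for deleting $i$ is positive, namely
\[
\OO(2),\qquad\OO(2),\qquad\OO(2)\oplus\OO(1)^{20}.
\]
Deleting $i$ is therefore smooth on stacks of maps, of relative dimension $3$, $3$ or $43$.

By the first paragraph, the resulting $L_{\{j\}}$-bundle is generically rigid. It is topologically trivial, because $\nu$ is a coroot of $L_{\{j\}}$. Hence it is trivial. Now every $\cE_t$ is trivial, so by (P2) the bundle on $B\times\PP^1$ is a pullback from $\PP^1$. This defines $\rho$, which is smooth and hence dominant.

Let $\{j\}$ be the final label at $t''$. Comparing dimensions by (P1) gives $10m-103=60k-103$, $60k-83$ or $60k-63$ for $j=2$, $4$ or $7$. So $k=\lfloor m/6\rfloor$.
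\end{proof}

\subsection*{Conformal blocks}

Let $\cN_{05}$ and $\cN_5$ be obtained from $\cN_0$ by changing the label at $\infty$. We consider them over the function field of $\mathrm{Sym}^k\PP^1$. The map $\cN_{05}\to\cN_0$ has fibre $G/P_5$, and $\cN_{05}\to\cN_5$ has fibre $\PP^4$.

The weight $\Lambda_0+\Lambda_5$ has degree one on both fibres. Its level $1+5=6$ is divisible by the marks at all other points. So it defines a line bundle $\Theta$ on $\cN_{05}$. This bundle is defined over the ground field, since its class is Galois invariant and the trivial torsor is a rational point.

\begin{proposition}\label{blocks}
\begin{itemize}
\item[(a)] The base locus of $|\Theta|$ has codimension at least $7$ in a general fibre $G/P_5$.
\item[(b)] $|\Theta|$ cuts out all hyperplanes on a general fibre $\PP^4$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Put $\sigma=3\varpi_8$. The sections of $\Theta$ are the blocks of level $6$ with weight $3\varpi_1$ at $t'$, a weight $\lambda\in\{2\varpi_2,\varpi_4,2\varpi_7\}$ at $t''$, weight $\sigma$ at each $t_i$, and weight $\varpi_5$ at $\infty$. They are invariant multilinear forms on the corresponding representations. At the trivial bundle with flags they are evaluated on extremal vectors.

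By \cite{TUY} and \cite[\S2.2]{Fa}, the blocks form a subbundle of the trivial bundle of invariant forms over $\overline M_{0,k+3}$. On a nodal curve, contracting blocks on the components along the nodes gives a block. By semicontinuity it suffices to prove (a) for one nodal curve and one choice of flags.

We write $\in$ for occurrence in a fusion product. At level $2$ we have $\varpi_8\cdot\varpi_8=0+\varpi_1$. Multiplying three nonzero sections of level $2$ gives
\[
0,\ \varpi_1,\ 3\varpi_1\in\sigma^2\qquad\text{at level }6 .
\]
If the levels of two weights add up to at most $6$, their fusion product is their tensor product. A tensor product contains the dominant conjugate of any sum of extremal weights of the two factors \cite{Ku}. This gives
\[
\varpi_2,\varpi_3,\varpi_7,\varpi_8\in\varpi_1\cdot\varpi_1,\qquad \varpi_5\in\varpi_1\cdot\varpi_2,\qquad \varpi_4\in\varpi_1\cdot\varpi_3 .
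\]
Hence $\varpi_5\in\sigma^6$, $\lambda\in\sigma^8$ and $\sigma\in\sigma^{12}$. All weights are self-dual. So $0\in\sigma^s$ for all $s\geq12$, and $0\in(3\varpi_1)\cdot\lambda\cdot\sigma^s$ for all $s\geq22$.

Take a curve with a central component through $\infty$ and eight tails. Seven tails carry six of the $t_i$ each. The last carries $t'$, $t''$ and the remaining $k-42\geq22$ points. Every tail has a nonzero block with weight $0$ at its node, and each of the first seven also has one with weight $\varpi_5$.

For $1\leq i\leq7$, use the weight $\varpi_5$ on the $i$-th tail and $0$ on the others. For general flags this gives a hyperplane section $H_i$ of $G/P_5$. Moving the flags on the $i$-th tail by an element of $G$ translates $H_i$ and fixes the other six. By Kleiman's theorem, seven general translates meet in codimension $7$.

(b) Let $\mathcal V$ be the direct image of $\Theta$ on $\cN_5$. It has rank $5$, and $h^0(\mathcal V)\geq7$ by (a). Suppose that its sections generate a subsheaf of rank $r\leq4$, with determinant $\mathcal D$. The kernel of evaluation is not constant, so its Pl\"ucker coordinates give $h^0(\mathcal D)\geq2$.

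Through every point of $\cN_5$ pass lines of type $0$ at an unmarked point $t$. On these lines the degree of a line bundle is its level, and $\mathcal V=\OO(6)^5$. So the level of $\mathcal D$ is nonnegative. The nonzero map $\mathcal D\to\wedge^r\mathcal V$ shows that it is at most $24$. But by (P3), $\mathrm{Pic}\,\cN_5$ is generated by a class of level $30$. Hence $\mathcal D$ is trivial, which contradicts $h^0(\mathcal D)\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
The modifications in Proposition \ref{langton} take place away from $\infty$. So $\rho$ lifts to a dominant map $M_A\dashrightarrow\cN_{05}$ which identifies the fibres $G/P_5$.

We claim that it also identifies the fibres $\PP^4$. A general point of $M_A$ gives a map $B\to\Bun(1|2|5)$ along which the $\PP^4$-bundle is trivial. Its constant sections form a family of curves parametrized by $\PP^4$. These agree away from $\infty$, so their images run through a fibre of $\cN_{05}\to\cN_5$. By Proposition \ref{hecke} they all have the same branch divisor. So the cover is constant on a dense open part of the family. Evaluating $x$ at a general point of $B$, the same proposition identifies the family linearly with a fibre of $M_A\dashrightarrow\HH$. This proves the claim.

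Let $\Sigma$ be the $\QQ$-span of the pullback to $M_A$ of a basis of $H^0(\Theta)$. Apply Proposition \ref{grassmann} to its base locus. By Proposition \ref{blocks}, $\Sigma$ cuts out all hyperplanes on the general fibre $\PP^4$ over $\HH$. It cuts out a base point free system of hyperplane sections on the general fibre $\Gr(3,5)$ over $M_D$.

Choose a dense open $U\subset M_A$ on which both fibrations are defined and $\Sigma$ has no base points. The variety
\[
\mathcal Z=\{(y,s_1,\dots,s_4)\in U\times\Sigma^4\mid s_1(y)=\dots=s_4(y)=0\}
\]
is a vector bundle over $U$, hence irreducible. Four general hyperplanes of $\PP^4$ meet in one point, so $\mathcal Z\to\HH\times\Sigma^4$ is birational.

By Bertini's theorem, the generic fibre of $\mathcal Z\to M_D\times\Sigma^4$ is dense in a smooth linear section of $\Gr(3,5)$ of codimension $4$. This is a quintic del Pezzo surface, and such a surface is rational over its field of definition by the theorem of Enriques and Swinnerton-Dyer, see \cite{SB}.

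Thus $\HH\times\Sigma^4$ and $M_D\times\PP^2\times\Sigma^4$ are birational over $\Sigma^4$. Restricting to a general rational point of $\Sigma^4$ shows that $\HH$ is birational over $\QQ$ to $M_D\times\PP^2$. The latter is rational by Proposition \ref{base}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gonal}]
A simply branched cover has no intermediate covers. A second pencil of degree $6$ would therefore map $C$ birationally onto its image in $\PP^1\times\PP^1$, forcing $g\leq25$. So $\HH$ is birational to the $6$-gonal locus.
\end{proof}

\end{document}
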